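\documentclass[reqno,a4paper]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\K}{\mathbb{K}}
\newcommand{\Op}{\mathfrak{L}}
\newcommand{\Lone}{\mathcal{L}_1}
\newcommand{\Bc}{\mathcal{B}}
\newcommand{\Ec}{\mathcal{E}}
\newcommand{\Fc}{\mathcal{F}}
\newcommand{\Gc}{\mathcal{G}}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\pd}{pd}
\DeclareMathOperator{\fd}{fd}
\DeclareMathOperator{\injd}{id}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\pr}{pr}

\begin{document}

\title[Homological dimensions of Banach spaces]{Higher extensions and homological\\ dimensions of Banach spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

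\begin{abstract}
We study higher extensions in the almost abelian category of Banach spaces. For every $n\geq 1$, the space $\Ext^n(X,Y)$ is shown to be non-zero for a large class of pairs, which includes $(\ell_2,\ell_2)$ and $(c_0,\ell_1)$. It follows that Hilbert space, and every infinite-dimensional space of non-trivial type, has infinite projective, flat and injective dimension. We also construct, for each $n\geq1$, a separable space whose projective and flat dimensions are exactly $n$.
\end{abstract}

\maketitle

\section{Introduction}

In \cite{DA}, which continues \cite{EGV}, the higher invariants of an object are obtained from $n$-fold extensions. These are cubes, built one direction at a time. The invariant computed on such a cube does not depend on the liftings used to compare it with another one, and it is given by a Hopf formula whose denominator is subject to a closure operator. Banach spaces are among the categories covered by that theory. In the present work we study a problem which is not considered there: the determination of the homological dimensions of Banach spaces.

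Let us first recall this problem. The category of Banach spaces has enough projective and enough injective objects, so the functors $\Ext^n$ are defined. The \emph{projective dimension} $\pd X$, the \emph{injective dimension} $\injd X$ and the \emph{flat dimension} $\fd X$ are the least lengths of resolutions of $X$ by projective spaces, injective spaces and $\Lone$-spaces respectively. The problem of computing them goes back to Wodzicki \cite{Wo}, and questions on the vanishing of higher $\Ext$ functors had been raised earlier by Palamodov \cite{Pal}. One expects the dimensions of the classical spaces to be infinite, with the obvious exceptions (see \cite{CCG}, and \cite{CC} for the general theory).

That $\Ext^1(\ell_2,\ell_2)\neq0$ is a theorem of Enflo, Lindenstrauss and Pisier \cite{ELP}, of which Kalton and Peck \cite{KP} gave a second proof. For $\Ext^1(c_0,\ell_1)\neq 0$ see \cite{CC04}. The next degree was reached much later by Cabello S\'anchez, Castillo, Corr\^ea, Ferenczi and Garc\'ia \cite{CCCFG}, who proved that $\Ext^2(\ell_2,\ell_2)\neq0$. In all degrees, it is shown in \cite{CCG} that $\Ext^n(\mathcal K,\mathcal K)\neq0$ for the complementably universal space $\mathcal K$ of Kadec. In the other direction, Bourgain's uncomplemented copy of $\ell_1$ in $\ell_1$ \cite{Bo} has a quotient of projective dimension $1$. As far as we know, it has remained open whether $\Ext^n(\ell_2,\ell_2)$ vanishes for some $n\geq3$, whether the dimensions of Hilbert space are finite, and whether any finite value larger than $1$ is attained. We answer the three questions.
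\begin{itemize}
\item For every $n\geq1$ one has $\Ext^n(\ell_2,\ell_2)\neq0$, so all three dimensions of $\ell_2$ are infinite. More generally, $\Ext^n(\ell_p,\ell_q)=0$ if and only if $p=1$ or $q=\infty$ (Theorem \ref{main} and Corollary \ref{lp}).
\item For every $n\geq1$ there is a separable space $X$ with $\pd X=\fd X=\injd X^*=n$ (Theorem \ref{finite}).
\end{itemize}

The idea is already visible for $n=1$. The Kalton--Peck space $Z$ is a space of pairs of sequences which fits in an exact sequence
\[
0\longrightarrow \ell_2\longrightarrow Z\longrightarrow \ell_2\longrightarrow 0 .
\]
A Euclidean space of dimension $4^r$ has a chain of orthonormal bases $\Bc_0,\dots,\Bc_r$, leading from the unit vectors to a Walsh basis, such that the linear section $v\mapsto(mv,v)$ is bounded on $\Bc_m$. A bounded linear section would differ from each of these by an operator of bounded normalised trace. The function $m\mapsto m$ on $\{0,\dots,r\}$ would then stay at bounded distance from a constant, which is absurd for large $r$.

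Now $Z$ is the value at the scalar field of a functor, and this functor can be applied to the extension itself. Repeating the operation gives an $n$-fold extension of Hilbert space. The segment $[0,r]$ is replaced by the cube $[0,r]^n$, and the triviality of the extension would make the volume of this cube comparable to the area of its boundary. For the second result we build a cube in the same way, starting from the gradient operators of expander graphs. Each new graph is chosen according to the space obtained at the previous step.

Three features of our proofs have counterparts in \cite{DA}: the inductive passage from an extension to a cube, the independence of liftings, and the attention paid to the closure of the denominator. In fact we prove that this denominator is not closed. The functor $Z$ is the vector-valued form of the construction of \cite{KP}, and the proof for $n=2$ in \cite{CCCFG} also splices maps of Kalton--Peck type. The comparison of volume and area is the familiar amenability argument (see \cite{BW}). The use of Poincar\'e inequalities on expanders comes from \cite{LLR}, and the truncation in Lemma \ref{graphs} is in the spirit of Matou\v{s}ek's extrapolation \cite{Ma}. No novelty is claimed for the case $n=1$ of either result.

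\tableofcontents

\section{Resolutions and extensions}

\subsection{The category of Banach spaces}

Spaces are Banach spaces over $\K=\mathbb R$ or $\mathbb C$, and operators are bounded linear maps. We write $\Op(X,Y)$ for the space of operators from $X$ to $Y$. Finite direct sums carry the sum norm.

\paragraph{Resolutions} A \emph{complex over $B$} is a chain complex $T$ of spaces in degrees $k\geq0$, together with an operator $\varepsilon\colon T_0\to B$ such that $\varepsilon d_1=0$. The \emph{cycles} are the elements of $\ker d_k$ for $k\geq 1$, and those of $\ker\varepsilon$ in degree $0$. The complex is
\begin{itemize}
\item \emph{free} if each $T_k$ is isometric to some $\ell_1(\Gamma)$;
\item \emph{of length $n$} if $T_k=0$ for $k>n$;
\item a \emph{resolution} if $\varepsilon$ is onto and every cycle is a boundary;
\item \emph{$M$-exact} if every element $x$ of $B$, and every cycle $x$, has a preimage of norm at most $M\|x\|$.
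\end{itemize}
By the open mapping theorem, a resolution satisfies the last condition for some $M$ in any finite range of degrees. Given two complexes over $B$, a \emph{lifting} from one to the other is a chain map which commutes with the maps to $B$.

\paragraph{The functors $\Ext^n$} Every space $X$ has a free resolution $P$, and for $n\geq1$
\begin{equation}\label{hopf}
\Ext^n(X,Y)=\frac{\{f\in\Op(P_n,Y)\mid fd_{n+1}=0\}}{\{kd_n\mid k\in\Op(P_{n-1},Y)\}}.
\end{equation}
This is the additive form of a Hopf formula. It agrees with the Yoneda definition, can also be computed from an injective resolution of $Y$, and has the usual long exact sequences (see \cite{Bu,CCG}). If $\Ext^n(X,Y)\neq0$, then $\pd X\geq n$ and $\injd Y\geq n$. For the flat dimension we use the following standard fact.

\begin{lemma}\label{dual}
One has $\Ext^n(X,Y^*)\cong\Ext^n(Y,X^*)$. If this space is non-zero, then $\fd X\geq n$.
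\end{lemma}

\begin{proof}
If $P$ is a free resolution of $X$, then $P^*$ is an injective resolution of $X^*$, and $\Op(P,Y^*)\cong\Op(Y,P^*)$. This gives the isomorphism. The dual of an $\Lone$-space $F$ is injective \cite{LR}, so $\Ext^k(F,Y^*)=0$ for all $k\geq1$. By dimension shifting, $\Ext^n(X,Y^*)=0$ whenever $X$ has a resolution by $\Lone$-spaces of length less than $n$.
\end{proof}

\subsection{Independence of liftings}

We need the comparison of liftings with control of the norms.

\begin{lemma}\label{baer}
Let $T$ be a resolution of $B$, and let $n\geq1$ and $D\geq1$. There is a constant $C$ such that the following holds for every free complex $Q$ over $B$ in which $\varepsilon,d_1,\dots,d_n$ have norm at most $D$.
\begin{enumerate}
\item There is a lifting $\phi\colon Q\to T$ with $\|\phi_k\|\leq C$ for $k\leq n$.
\item Assume that $T$ has length $n$. If $\phi,\psi\colon Q\to T$ are liftings whose components have norm at most $D$, then $\phi_n-\psi_n=hd_n$ for some $h\colon Q_{n-1}\to T_n$ with $\|h\|\leq C$.
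\end{enumerate}
\end{lemma}

\begin{proof}
Choose $M$ such that $T$ is $M$-exact in degrees at most $n$. An operator from $\ell_1(\Gamma)$ to $B$, or to the cycles of such a degree, can be lifted at the cost of a factor $M$ in norm: one lifts the images of the unit vectors.

For (1), let $\phi_0$ lift $\varepsilon$ and let $\phi_k$ lift $\phi_{k-1}d_k$. Then $\|\phi_k\|\leq(MD)^{k+1}$ for $k\leq n$.

For (2), let $h_0\colon Q_0\to T_1$ lift $\phi_0-\psi_0$. If $h_{k-1}$ has been constructed, the operator $\phi_k-\psi_k-h_{k-1}d_k$ takes its values in the cycles. We lift it to $h_k\colon Q_k\to T_{k+1}$, with $\|h_k\|\leq MD(2+\|h_{k-1}\|)$. Since $T_n$ contains no non-zero cycle, $h=h_{n-1}$ is as required.
\end{proof}

\subsection{Adding a direction}

For a chain map $\iota\colon T'\to T''$, the complex $\Cone(\iota)$ is given by
\[
\Cone(\iota)_k=T''_k\oplus T'_{k-1},\qquad d(a,b)=(da+\iota b,\,-db),
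\]
where $T'_{-1}=0$. If $T'$ and $T''$ are the total complexes of two $(n-1)$-cubes and $\iota$ comes from a morphism of cubes, this is the total complex of the resulting $n$-cube.

\begin{lemma}\label{cone}
Let $M\geq 1$, and let $T'$ and $T''$ be $M$-exact resolutions of $B'$ and $B''$ whose maps $\varepsilon$ have norm at most $M$. Let $\iota\colon T'\to T''$ be a chain map with components of norm at most $M$, lying over an operator $\iota\colon B'\to B''$ such that $\|x\|\leq M\|\iota x\|$ for all $x\in B'$. Then $\Cone(\iota)$ is a $3M^5$-exact resolution of $B''/\iota B'$.
\end{lemma}

\begin{proof}
An element $x$ of $B''/\iota B'$ has a preimage in $T''_0$ of norm at most $2M\|x\|$.

Let $a\in T''_0$ be a cycle of the cone. Then $\varepsilon a=\iota x$ with $\|x\|\leq M^2\|a\|$, and $x=\varepsilon b$ with $\|b\|\leq M^3\|a\|$. Since $\varepsilon(a-\iota b)=0$, we have $a-\iota b=da'$ with $\|a'\|\leq(M+M^5)\|a\|$. Thus $a=d(a',b)$.

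Let $(a,b)$ be a cycle of degree $k\geq1$. Then $b$ is a cycle of $T'$. This is clear for $k\geq2$, and for $k=1$ it follows from $\iota\varepsilon b=-\varepsilon da=0$. Write $b=db'$ with $\|b'\|\leq M\|b\|$. Then $a+\iota b'$ is a cycle of $T''$, so it equals $da'$ with $\|a'\|\leq M\|a\|+M^3\|b\|$. Thus $(a,b)=d(a',-b')$.
\end{proof}

\subsection{Higher extensions of Hilbert space}\label{KPsection}

\paragraph{The Kalton--Peck functor} For a space $Y$, let $Z(Y)$ be the set of pairs $(u,v)$ of sequences in $Y$ for which
\[
\|(u,v)\|=\max\Big\{\|v\|_{\ell_2(Y)},\ \sup_t\sum_i t_i\,\|u_i+(\log_2t_i)\,v_i\|\Big\}
\]
is finite. The supremum is taken over the finitely supported sequences $t$ with $t_i\geq0$ and $\sum t_i^2\leq1$, and terms with $t_i=0$ are omitted. This is a norm. An operator $A\colon Y\to Y'$ acts coordinatewise, with $\|Z(A)\|\leq\|A\|$. For $v\in\ell_2(Y)$ we put $\kappa(v)_i=-(\log_2\|v_i\|)\,v_i$, and $\kappa(v)_i=0$ if $v_i=0$.

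\begin{lemma}\label{KPlemma}
The space $Z(Y)$ is complete, and the maps $\iota(u)=(u,0)$ and $\pi(u,v)=v$ form a natural exact sequence
\begin{equation}\label{KPseq}
0\longrightarrow\ell_2(Y)\overset{\iota}{\longrightarrow}Z(Y)\overset{\pi}{\longrightarrow}\ell_2(Y)\longrightarrow0
\end{equation}
in which $\iota$ is isometric. If $\|v\|\leq1$, then $\|(\kappa(v),v)\|\leq2$.
\end{lemma}

\begin{proof}
The duality of $\ell_2$ gives $\|(u,0)\|=\|u\|_{\ell_2(Y)}$. The inequality $|x|\leq|\sinh x|$ gives $st\,|\ln(t/s)|\leq(s^2+t^2)/2$ for $s,t>0$. Hence, if $\|v\|\leq1$,
\[
\sum_i t_i\|v_i\|\,\Big|\log_2\frac{t_i}{\|v_i\|}\Big|\leq\frac1{2\ln2}\sum_i\big(t_i^2+\|v_i\|^2\big)\leq2 .
\]
This proves the last assertion. It shows that $\pi$ is onto and that the quotient norm is equivalent to the norm of $\ell_2(Y)$. A normed space with a complete subspace and a complete quotient by that subspace is complete.
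\end{proof}

For $y\in Y$, the operator $\K\to Y$, $1\mapsto y$, induces maps $\ell_2\to\ell_2(Y)$ and $Z(\K)\to Z(Y)$. We write them $v\mapsto v\otimes y$ and $z\mapsto z\otimes y$. They have norm at most $\|y\|$ and are natural in $Y$.

\paragraph{The resolutions $T^n$} Put $H_0=\K$ and $H_n=\ell_2(H_{n-1})$, so that $H_n$ is a separable infinite-dimensional Hilbert space for $n\geq1$. Let $T^0$ be $\K$ in degree $0$, viewed as a resolution of $H_0$, and define inductively
\[
T^n=\Cone\big(\iota\colon\ell_2(T^{n-1})\to Z(T^{n-1})\big).
\]
This is a complex over $H_n$ by means of $\ell_2(\varepsilon)\circ\pi$.

\begin{proposition}\label{Tn}
The complex $T^n$ is a resolution of $H_n$ of length $n$, and $T^n_n=H_n$.
\end{proposition}

\begin{proof}
By induction. The resolution $T^{n-1}$ is $M$-exact for some $M$, so $\ell_2(T^{n-1})$ is a resolution of $\ell_2(H_{n-1})$. The long exact homology sequence of \eqref{KPseq} shows that $Z(T^{n-1})$ is a resolution of $Z(H_{n-1})$. By Lemma \ref{cone}, the cone is a resolution of $Z(H_{n-1})/\iota\,\ell_2(H_{n-1})$, which $\pi$ identifies with $H_n$. Its top term is $\ell_2(T^{n-1}_{n-1})=H_n$.
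\end{proof}

In the language of \cite{DA}, the maps $\pi$ in the $n$ directions form an $n$-fold extension of $H_n$. The complex $T^n$ is the total complex of its cube of kernels, and $T^n_n$ is its direction.

\section{Homological dimensions}

\subsection{A cubical free complex}

We fix integers $n\geq1$ and $r\geq1$.

\paragraph{A chain of bases} Let $\Ec$ be the standard basis of $\K^4$, and let
\begin{align*}
\Fc&=\tfrac12\{(1,1,1,1),\ (1,1,-1,-1),\ (1,-1,1,-1),\ (1,-1,-1,1)\},\\
\Gc&=\tfrac12\{(-1,1,1,1),\ (1,-1,1,1),\ (1,1,-1,1),\ (1,1,1,-1)\}.
\end{align*}
These three bases are orthonormal, and two vectors from different bases have inner product $\pm\frac12$.

Let $V=(\K^4)^{\otimes r}$. We view $V$ as a subspace of $\ell_2$ by identifying the basis $\Ec^{\otimes r}$ with the first $4^r$ unit vectors. For $0\leq m\leq r$, consider the orthonormal basis
\[
\Bc_m=\Fc^{\otimes m}\otimes\Ec^{\otimes(r-m)}
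\]
of $V$. It has the following properties.
\begin{itemize}
\item[(B1)] For $m\geq1$, each vector of $\Bc_m$ is a combination of four vectors of $\Bc_{m-1}$ with coefficients $\pm\frac12$.
\item[(B2)] The non-zero coordinates of $b\in\Bc_m$ have modulus $2^{-m}$. Thus $\kappa(b)=mb$, and $\|(mb,b)\|\leq2$ in $Z(\K)$.
\end{itemize}

\paragraph{Three norms} Let $W=V^{\otimes n}\subseteq H_n$ and $N=\dim W=4^{nr}$. We write $\pr\colon H_n\to W$ for the orthogonal projection. Let $L_p^N$ denote the $L_p$-space of the uniform probability on $N$ points. We identify $w\in W$ with the function $g\mapsto N^{1/2}\langle w,g\rangle$ on the basis $\Gc^{\otimes nr}$. This gives norms $\|w\|_1\leq\|w\|_2\leq\|w\|_\infty$ on $W$, for which it is isometric to $L_1^N$, $L_2^N$ and $L^N_\infty$. The second one is the norm of $H_n$.

A vector $b\in\Bc_{m_1}\otimes\dots\otimes\Bc_{m_n}$ satisfies $|\langle b,g\rangle|=N^{-1/2}$ for all $g\in\Gc^{\otimes nr}$. Consequently
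\begin{equation}\label{flat}
\|b\|_\infty=1,\qquad |\langle w,b\rangle|\leq\|w\|_1\quad\text{for all }w\in W .
\end{equation}

\paragraph{The complex $Q$} Give $[0,r]^n$ its cubical cell structure. A cell is a product of $n$ factors, each of which is a vertex $[m]$ or an edge $[m-1,m]$. The boundary operator is defined inductively by
\begin{align*}
\partial([m]\times\sigma)&=[m]\times\partial\sigma,\\
\partial([m-1,m]\times\sigma)&=[m]\times\sigma-[m-1]\times\sigma-[m-1,m]\times\partial\sigma .
\end{align*}
If $(m_1,\dots,m_n)$ is the largest vertex of a cell $\sigma$, we put $\Bc_\sigma=\Bc_{m_1}\otimes\dots\otimes\Bc_{m_n}$.

Let $Q=Q^n$ be the cellular chain complex of $[0,r]^n$ with coefficients in $W$, so that $d(\sigma\otimes w)=\partial\sigma\otimes w$. We give $Q_k$ the $\ell_1$-norm with respect to the basis
\[
\{\sigma\otimes b\mid \dim\sigma=k,\ b\in\Bc_\sigma\}.
\]
For a vertex $\sigma$ we set $\varepsilon(\sigma\otimes w)=w$. Then $Q$ is a free complex over $W$, and hence over $H_n$. By (B1) one has $\|d_k\|\leq3n$. By \eqref{flat} one has $\|\varepsilon\|\leq1$, even when $W$ carries the norm $\|\cdot\|_\infty$.

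\begin{lemma}\label{phi}
There is a lifting $\phi\colon Q\to T^n$ with components of norm at most $2^n$, such that $\phi_n(\sigma\otimes w)=w$ for every $n$-cell $\sigma$ and every $w\in W$.
\end{lemma}

\begin{proof}
We use induction on $n$, starting with the identity of $Q^0=T^0=\K$. Let $\phi'\colon Q^{n-1}\to T^{n-1}$ be given. For a cell $\sigma$ of $[0,r]^{n-1}$, $v\in V$ and $w\in V^{\otimes(n-1)}$, put $y=\phi'(\sigma\otimes w)$ and
\begin{align*}
\phi\big(([m]\times\sigma)\otimes(v\otimes w)\big)&=\big((mv,v)\otimes y,\ 0\big),\\
\phi\big(([m-1,m]\times\sigma)\otimes(v\otimes w)\big)&=\big(0,\ v\otimes y\big).
\end{align*}
On cells of the first kind, $\phi$ commutes with $d$ and $\varepsilon$ by naturality. On cells of the second kind, both $d\phi$ and $\phi d$ take the value
\[
\big((v,0)\otimes y,\ -v\otimes dy\big),
\]
because $(mv,v)-((m-1)v,v)=(v,0)$. The norm of $\phi$ is computed on basis vectors. For these $v\in\Bc_m$, so (B2) gives $\|\phi\|\leq2\|\phi'\|$. The formula for $\phi_n$ follows from the second line of the definition.
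\end{proof}

\begin{lemma}\label{trace}
Let $\eta\colon Q_{n-1}\to(W,\|\cdot\|_1)$ be an operator such that $\pr\phi_n=\eta d_n$. Then $\|\eta\|\geq r/(2n)$.
\end{lemma}

\begin{proof}
For an $(n-1)$-cell $\tau$, let $a(\tau)$ be the normalised trace of the endomorphism $w\mapsto\eta(\tau\otimes w)$ of $W$. The trace can be computed in the orthonormal basis $\Bc_\tau$, so \eqref{flat} gives
\[
|a(\tau)|=\frac1N\Big|\sum_{b\in\Bc_\tau}\langle\eta(\tau\otimes b),b\rangle\Big|\leq\|\eta\| .
\]
Extend $a$ linearly to chains. For an $n$-cell $\sigma$, the endomorphism $w\mapsto\eta(\partial\sigma\otimes w)$ is the identity by Lemma \ref{phi}. Hence $a(\partial\sigma)=1$. We sum over the $r^n$ cells of dimension $n$. The interior faces cancel and $2nr^{n-1}$ faces remain, so $r^n\leq2nr^{n-1}\|\eta\|$.
\end{proof}

\subsection{Spaces of infinite dimension}

We consider the following conditions on spaces $X$ and $Y$.
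\begin{description}
\item[(F1)] There is a constant $K$ such that, for every $N$, the identity $L_\infty^N\to L_2^N$ factors as $\beta\alpha$, with $\alpha\colon L^N_\infty\to X$ and $\beta\colon X\to L_2^N$ of norm at most $K$.
\item[(F2)] There is a constant $K$ such that, for every $N$, the identity $L_2^N\to L_1^N$ factors as $\delta\gamma$, with $\gamma\colon L^N_2\to Y$ and $\delta\colon Y\to L_1^N$ of norm at most $K$.
\end{description}
Hilbert space satisfies both. Other examples are given in Section \ref{examples}.

\begin{theorem}\label{main}
Let $X$ satisfy \textup{(F1)} and let $Y$ satisfy \textup{(F2)}. For every $n\geq1$ and every free resolution $P$ of $X$, the denominator in \eqref{hopf} is not closed. In particular $\Ext^n(X,Y)$ is non-zero, and even infinite-dimensional.
\end{theorem}

\begin{proof}
Suppose that the denominator is closed. By the open mapping theorem there is a constant $M$ such that each of its elements $f$ can be written $kd_n$ with $\|k\|\leq M\|f\|$. We let $r$ vary, and we call a family of operators \emph{bounded} if its norms admit a bound independent of $r$. Let $\alpha,\beta,\gamma,\delta$ be given by (F1) and (F2) for $N=4^{nr}$, with $L_p^N$ identified with $W$ as above.

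The operator $\beta\varepsilon\colon P_0\to W\subseteq H_n$ makes $P$ a free complex over $H_n$. By Lemma \ref{baer}(1) there is a bounded lifting $\theta\colon P\to T^n$. Since $W$ is finite-dimensional, there is also an operator $s\colon W\to T^n_0$ with $\varepsilon s=1_W$. It gives a second lifting, equal to $s\beta\varepsilon$ in degree $0$ and to zero in all other degrees. Lemma \ref{baer}(2), applied for this fixed $r$, shows that $\theta_n$ factors through $d_n$. So the bounded family $\gamma\pr\theta_n\colon P_n\to Y$ lies in the denominator of \eqref{hopf}. By the choice of $M$,
\begin{equation}\label{step1}
\gamma\pr\theta_n=kd_n\qquad\text{with $k\colon P_{n-1}\to Y$ bounded.}
\end{equation}

The operator $\alpha\varepsilon\colon Q_0\to X$ has norm at most $K$, and it makes $Q$ a free complex over $X$. By Lemma \ref{baer}(1) there is a lifting $\psi\colon Q\to P$ which is bounded in degrees at most $n$. Since $\beta\alpha$ is the identity of $W$, both $\theta\psi$ and $\phi$ are bounded liftings from $Q$ to $T^n$ over $H_n$. By Lemma \ref{baer}(2),
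\begin{equation}\label{step2}
\phi_n-\theta_n\psi_n=hd_n\qquad\text{with $h\colon Q_{n-1}\to H_n$ bounded.}
\end{equation}

Since $\delta\gamma$ is the identity of $W$, equations \eqref{step1} and \eqref{step2} give
\[
\pr\phi_n=\delta kd_n\psi_n+\pr hd_n=(\delta k\psi_{n-1}+\pr h)\,d_n .
\]
The operators $\delta k\psi_{n-1}+\pr h\colon Q_{n-1}\to(W,\|\cdot\|_1)$ form a bounded family. For large $r$ this contradicts Lemma \ref{trace}.

Finally, the numerator of \eqref{hopf} is a Banach space and the denominator is the range of an operator. Such a range is closed if it has finite codimension.
\end{proof}

\begin{corollary}\label{dims}
If $X$ satisfies \textup{(F1)}, then $\pd X=\fd X=\infty$. If $Y$ satisfies \textup{(F2)}, then $\injd Y=\infty$.
\end{corollary}

\begin{proof}
One has $\Ext^n(X,\ell_2)\neq0$ and $\Ext^n(\ell_2,Y)\neq0$ for all $n\geq 1$. For the flat dimension, apply Lemma \ref{dual}.
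\end{proof}

\subsection{Spaces of finite dimension}

\paragraph{Gradient operators} Consider a finite regular graph with vertex set $\Omega$ and set of oriented edges $E$. Both sets carry the uniform probability. Let $\Omega'=E\sqcup\{*\}$, where the point $*$ has mass $1$. For a space $Y$ we define
\[
j\colon L_1(\Omega;Y)\to L_1(\Omega';Y),\qquad (jf)(x,y)=f(x)-f(y),\quad (jf)(*)=\int f .
\]
This operator is natural in $Y$ and has norm at most $3$.

\begin{lemma}\label{graphs}
Let $Y$ be a finite-dimensional space and let $K>0$. There is a graph for which
\begin{enumerate}
\item $\|f\|\leq10\|jf\|$ for every $f\in L_1(\Omega;Y)$;
\item some $f\in L_1(\Omega;\ell_\infty(\Omega))$ satisfies $\|jf\|\leq1$ and $\|f\|\geq K$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $e$ be the real dimension of $Y$ and let $\lambda=1/(2e+2)$. Write $A$ for the operator which averages a function over the neighbours of a vertex. For each prime $q\equiv1\pmod 4$ there are arbitrarily large connected $(q+1)$-regular graphs such that $A$ has norm at most $2\sqrt q/(q+1)$ on the scalar functions of mean zero in $L_2(\Omega)$ \cite{LPS}. We fix $q$ so that this norm is at most $\lambda$. The degree being fixed, we can then choose the graph so large that its path metric $\rho$ satisfies $\iint\rho\geq K$.

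For (2), put $f(x)=\rho(x,\cdot)-\int\rho(x',\cdot)\,dx'$. This function is $1$-Lipschitz and has mean zero, so $\|jf\|\leq1$. Evaluating $f(x)$ at the point $x$ gives $\|f(x)\|\geq\int\rho(x',x)\,dx'$. Hence $\|f\|\geq K$.

For (1) it suffices to show that $m\leq10D$ when $f$ has mean zero, where
\[
m=\|f\|,\qquad D=\int_E\|f(x)-f(y)\| .
\]
If $S\subseteq\Omega$ has measure $s$, then
\[
\int_E|1_S(x)-1_S(y)|=2\langle1_S,(1-A)1_S\rangle\geq s(1-s)=\frac12\iint|1_S(x)-1_S(y)| .
\]
We integrate this inequality over the level sets of the function $x\mapsto\|f(x)\|$, whose mean is $m$. This gives
\[
\int\big|\,\|f(x)\|-m\,\big|\,dx\leq2D .
\]
Put $g(x)=mf(x)/\|f(x)\|$, with $g(x)=0$ where $f(x)=0$. Then $\|f-g\|\leq2D$, and therefore $\|\int g\|\leq2D$.

In an Auerbach basis of the real space $Y$, each of the $e$ coordinates of $g$ is bounded by $m$. Applying the spectral bound to each coordinate gives $\|A(g-\int g)\|\leq e\lambda m\leq m/2$. Moreover $A$ is a contraction of $L_1(\Omega;Y)$, and $\|f-Af\|\leq D$. Thus
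\begin{align*}
m&\leq\|f-Af\|+\|A(f-g)\|+\Big\|A\Big(g-\int g\Big)\Big\|+\Big\|\int g\Big\|\\
&\leq D+2D+\frac m2+2D ,
\end{align*}
which is the required inequality.
\end{proof}

\begin{theorem}\label{finite}
For every $n\geq1$ there is a separable space $X$ which has a free resolution of length $n$ and satisfies $\Ext^n(X,\ell_1)\neq0$. Consequently
\[
\pd X=\fd X=\injd X^*=n .
\]
\end{theorem}

\begin{proof}
Fix an integer $K\geq1$. We construct finite-dimensional spaces $B_i$ and finite-dimensional free resolutions $R^i$ of $B_i$, of length $i$. Let $B_0=\K$, and let $R^0$ be $\K$ in degree $0$. Given $R^{i-1}$, apply Lemma \ref{graphs} to $Y=B_{i-1}$ and $K$. This gives a graph, with sets $\Omega_i,\Omega_i'$ and operator $j_i$, and a function $f_i$ as in part (2) of that lemma. Put
\begin{align*}
B_i&=L_1(\Omega'_i;B_{i-1})/j_iL_1(\Omega_i;B_{i-1}),\\
R^i&=\Cone\big(j_i\colon L_1(\Omega_i;R^{i-1})\to L_1(\Omega'_i;R^{i-1})\big).
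\end{align*}
The complex $R^i$ is free, its differentials have norm at most $3i$, and its map $\varepsilon$ has norm at most $1$. If $R^{i-1}$ is $M_{i-1}$-exact, then so are $L_1(\Omega_i;R^{i-1})$ and $L_1(\Omega_i';R^{i-1})$, as one sees pointwise. By Lemma \ref{graphs}(1) and Lemma \ref{cone}, $R^i$ is then $M_i$-exact with $M_i=3\max(M_{i-1},10)^5$. Starting from $M_0=1$, we obtain constants which do not depend on $K$.

We claim that every left inverse $s$ of $d_n\colon R^n_n\to R^n_{n-1}$ has norm at least $K/n$. By construction,
\[
R^n_n=L_1(\Omega_n\times\dots\times\Omega_1),\qquad
R^n_{n-1}=\bigoplus_{i=1}^nL_1(\Omega_n\times\dots\times\Omega'_i\times\dots\times\Omega_1),
\]
and the $i$-th component of $d_n$ is $\pm j_i$ acting in the variable of $\Omega_i$. An operator between finite-dimensional $L_1$-spaces extends with the same norm to functions with values in any Banach space, as one checks on point masses. So $\|f\|\leq\|s\|\,\|d_nf\|$ for every vector-valued function $f$. Take
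\[
f(x_n,\dots,x_1)=f_n(x_n)\otimes\dots\otimes f_1(x_1)\in\ell_\infty(\Omega_n\times\dots\times\Omega_1).
\]
Then $\|f\|=\prod_i\|f_i\|$, whereas
\[
\|d_nf\|=\sum_i\|j_if_i\|\prod_{l\neq i}\|f_l\|\leq\frac nK\,\|f\| .
\]
This proves the claim.

Now let $X$ be the $\ell_1$-sum, over $K=1,2,\dots$, of the spaces $B_n$. Let $R$ be the $\ell_1$-sum of the complexes $R^n$. All the bounds above are uniform in $K$, so $R$ is a free resolution of $X$ of length $n$, and $R_n$ is isometric to $\ell_1$. The identity of $R_n$ belongs to the numerator of \eqref{hopf}. If it belonged to the denominator, $d_n$ would have a left inverse $s$. Compressing $s$ to the $K$-th summand would give $\|s\|\geq K/n$ for every $K$. Therefore $\Ext^n(X,\ell_1)\neq0$.

Since $\ell_1=c_0^*$, Lemma \ref{dual} gives $\fd X\geq n$ and $\Ext^n(c_0,X^*)\neq0$. The resolutions $R$ and $R^*$ give the upper bounds.
\end{proof}

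\section{Examples}\label{examples}

\subsection{Type and cotype}

A space which contains the spaces $\ell_2^N$ uniformly complemented satisfies both (F1) and (F2). Every infinite-dimensional space of type $p>1$ has this property, by the theorems of Pisier \cite{Pi} and of Figiel and Tomczak-Jaegermann \cite{FT}.

A space without finite cotype contains the spaces $\ell_\infty^N$ uniformly \cite{MP}. These copies are uniformly complemented because $\ell_\infty^N$ is injective, so such a space satisfies (F1). Finally, a space which contains the spaces $\ell_1^N$ uniformly complemented satisfies (F2). Theorem \ref{main} and Corollary \ref{dims} now give the following.

\begin{corollary}\label{type}
If $X$ and $Y$ are infinite-dimensional spaces of non-trivial type, then $\Ext^n(X,Y)\neq0$ for all $n\geq1$, and $\pd X=\fd X=\injd X=\infty$. An infinite-dimensional space of finite flat dimension has trivial type and finite cotype. \qed
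\end{corollary}

\subsection{Classical spaces}

\begin{corollary}\label{lp}
Let $1\leq p,q\leq\infty$ and $n\geq1$. Then $\Ext^n(\ell_p,\ell_q)=0$ if and only if $p=1$ or $q=\infty$. Moreover $\Ext^n(c_0,\ell_q)\neq0$ for all $q<\infty$.
\end{corollary}

\begin{proof}
The space $\ell_1$ is projective and $\ell_\infty$ is injective. The spaces $c_0$ and $\ell_p$ with $p>1$ satisfy (F1), and the spaces $\ell_q$ with $q<\infty$ satisfy (F2).
\end{proof}

In the same way, $L_p[0,1]$ for $1<p\leq\infty$ and all infinite-dimensional spaces of continuous functions on a compact space have infinite projective and flat dimension. The spaces $L_q[0,1]$ for $1\leq q<\infty$ have infinite injective dimension. The Schatten classes $S_p$ for $1\leq p\leq\infty$, the algebra $\Op(\ell_2,\ell_2)$ and the Hardy space $H^1$ contain complemented copies of $\ell_2$, so their three dimensions are all infinite.

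The method has one natural limit. Condition (F2) fails for $c_0$, since $\Ext^1(\ell_2,c_0)=0$ by Sobczyk's theorem. Our results therefore give no information on the injective dimension of $c_0$.

\end{document}
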